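\documentclass{amsart}
\usepackage{amsthm,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\Aff}{{\mathbb A}}
\newcommand{\Gm}{{\mathbb G}_{\mathbf m}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\tS}{{\widetilde S}}
\newcommand{\loc}{{\operatorname{loc}}}
\newcommand{\vir}{{\operatorname{vir}}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Spec}{\operatorname{Spec}}

\begin{document}
\title[A formula for Witten's class]{A Chern class formula for Witten's class in all genera}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a closed formula for Witten's virtual class on the stack of
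twisted spin curves with narrow markings. It holds in the Chow group,
in every genus, for every quasi-homogeneous isolated singularity and
every admissible group of diagonal symmetries. Its ingredients are
Chern classes on a blow-up of the loci where the cohomology of the
spin bundles jumps. The potential enters only through its weights.

The same theorem yields a quantum Lefschetz formula in all genera for
complete intersections in weighted projective spaces, with no
convexity hypothesis. As a result, their Gromov--Witten invariants
with ambient insertions are sums of ordinary Bott residues on smooth
proper stacks.
\end{abstract}

\maketitle

Abramovich and Jarvis \cite{AJ} compactified the stack of $r$-spin
curves using twisted curves, on which the root $\cL$ of $\omega_{\log}$
remains a line bundle. The main reason for wanting such a stack is
Witten's class \cite{Witten, JKV}. Let $\pi$ be the universal curve.
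If $\cL$ has no sections on any fiber, which is called the concave
case, Witten's class is the top Chern class of $(R^1\pi_*\cL)^\vee$.
In general the space of sections jumps, and the class is not a Chern
class of $-R\pi_*\cL$ or of its dual. It is then constructed using the
potential $W=x^r$, by analysis or by algebra \cite{Witten, PV, Chiodo}.
The same holds for the classes which Fan, Jarvis and Ruan attach to
other singularities $W$ \cite{FJR, CLL}.

We show here that these classes can always be written in terms of
Chern classes, provided one records how the cohomology jumps. Blow up
the stack until the matrix representing $R\pi_*\cL$ has elementary
divisors $0=D_0\le D_1\le\dots\le D_m$. On each difference
$E_k=D_{k+1}-D_k$, and on the whole blow-up $E_m$, there are vector
bundles $K_k$ and $Q_k$ which take the place of $H^0$ and $H^1$. Let
$F_k$ be the quotient of the equivariant Euler classes of $Q_k$ and
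$K_k$, taken with the weights $(1/r-1)\tau$ and $\tau/r$ respectively.
We prove that the pushforward of
$$
\frac{\tau}{\tau-D_m}\,F_m\cap[E_m]\;-\;
\sum_{k<m}\frac{\tau}{(\tau-D_k)(\tau-D_{k+1})}\,F_k\cap[E_k]
$$
is a polynomial in $\tau$, and that its constant term is Witten's class
up to sign. For a general $W$ one replaces $1/r$ by the weights of the
variables. The potential is needed only in the proof.

Several formulas beyond the concave case were known. Gu\'er\'e computed
the class for chain and certain loop polynomials in genus zero
\cite{Guere}, and its product with the top Hodge class in higher genus
\cite{Guere-Hodge}. For semisimple theories the image of the class in
the cohomology of $\overline{\mathcal M}_{g,n}$ is given by the
Givental--Teleman classification; see \cite{PPZ} for $W=x^r$.
Logarithmic compactifications \cite{CJRS, CJR} make torus localization
available, at the cost of further virtual classes which are defined
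using $W$. We know of no earlier formula in terms of Chern classes
which applies to all $W$ and all genera.

Our blow-up is the derived resolution of Hu and Li \cite{HL}, which
grew out of the work of Vakil and Zinger \cite{VZ}. It has been used to
define \emph{reduced} Gromov--Witten invariants in all genera
\cite{HL, CMMP}. These were compared with the usual invariants by Li
and Zinger in genus one \cite{LZ}, and by Lee, Li and Oh for quasimaps
of genus two \cite{LLO}. In large degree, the reduced class is the
contribution of the first term above, and the other terms give the
difference in every genus.

The first section recalls Witten's class, and isolates the features of
its construction that we use. The second describes the blow-up and
states the formula, and the third contains the proof. The proof uses
MacPherson's graph construction \cite[18.1]{Fulton}, in the form of the
chains of rational curves which Thaddeus \cite{Thaddeus} associates to
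complete collineations. It also uses the scaling action on the normal
cone, as in \cite{Thomas}. The new point is to combine this scaling
with the weights of $W$ so that the cosection becomes invariant. In the
fourth section we apply the formula to spin curves, and in the fifth to
twisted stable maps. The last section says what is left open.

\section{Twisted spin curves with sections}

We work over $\CC$. Chow groups have rational coefficients
\cite{Kresch}, and are only used on Deligne-Mumford stacks of finite
type. We use the same letter for a vector bundle, its pullbacks and its
total space, and the same letter for a Cartier divisor and its first
Chern class. For a vector bundle $F$ we write
$$e_z(F)=\sum_j z^{\,\rk F-j}\,c_j(F).$$
The rank need only be locally constant. Chern classes of positive
degree are nilpotent, so $e_z(F)$ is invertible as soon as $z$ is.

\subsection{Twisted spin curves}\label{spin}
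Let $W(x_1,\ldots,x_N)$ be a polynomial with an isolated singularity at
the origin, homogeneous of degree $d$ for integer weights $0<w_i<d$.
Put $q_i=w_i/d$. Let $G$ be an admissible group, that is, a finite
group of diagonal symmetries of $W$ containing the element with entries
$\exp(2\pi\sqrt{-1}\,q_i)$.

A \emph{twisted $G$-spin curve} is a balanced twisted curve $\cC$
\cite{AV} with stable coarse pointed curve, together with line bundles
$\cL_1,\ldots,\cL_N$ and compatible isomorphisms
$$\mathfrak m(\cL_1,\ldots,\cL_N)\simeq
\omega_{\log}^{\otimes\deg(\mathfrak m)/d}$$
for the $G$-invariant Laurent monomials $\mathfrak m$. The induced
morphism $\cC\to\mathcal B\Gm^N$ is required to be representable. For
$W=x^r$ these are the twisted $r$-spin curves of \cite{AJ}. Twisted
$G$-spin curves of genus $g$ with $n$ markings form a smooth proper
Deligne-Mumford stack with projective coarse moduli space
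\cite{AJ, FJR}.

A connected component $S$ of this stack is \emph{narrow} if the
stabilizer of each marking acts nontrivially on each $\cL_i$. We write
$\pi:\cC\to S$ for its universal curve, and
$\delta=-\sum_i\chi(\cL_i)$.

\subsection{Witten's class}\label{witten}
We recall the construction of Chang, Li and Li \cite{CLL} on a narrow
component $S$. Represent $R\pi_*\cL_i$ by a map of vector bundles
$\varphi_i:A_i\to B_i$, and let $\varphi:A\to B$ be the direct sum. The
stack of spin curves with sections $s_i\in H^0(\cL_i)$ is the zero
locus $Z=\{\varphi(a)=0\}$ in $A$. Its normal cone $C$ lies in $B|_Z$.
The potential defines a cosection $\sigma:B|_Z\to\cO_Z$. At a point
$s$ it factors through $\bigoplus H^1(\cL_i)$, where it is given by
$$\dot s\longmapsto\sum_i\partial_iW(s)\,\dot s_i\in
H^1(\omega)=\CC.$$
It is shown in \cite{CLL} that $\sigma$ is surjective away from the
zero section $S\subset Z$, and that the support of $C$ lies in its
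kernel.

In this situation Kiem and Li \cite{KL} define a class $[Z]^\loc$ on
the locus $Z(\sigma)$ where $\sigma$ vanishes. It is a sum over the
irreducible components $C'$ of $C$, counted with their multiplicities.
If $C'$ lies over $Z(\sigma)$, it contributes its intersection
$0^!_B[C']$ with the zero section. Otherwise, let $b:Z'\to Z$ be the
blow-up of the image ideal of $\sigma$, with exceptional divisor $F$.
The strict transform $C''$ of $C'$ lies in the kernel $B'$ of the
surjection $B\to\cO_{Z'}(-F)$, and $C'$ contributes
\begin{equation}\label{eq:KL}
b_*\bigl(-F\cdot 0^!_{B'}[C'']\bigr).
\end{equation}
Since $-F$ is the Euler class of $B/B'$, the image of $[Z]^\loc$ in
$A_*(Z)$ is $0^!_B[C]$.

\emph{Witten's class} is $c_W=(-1)^\delta[Z]^\loc\in A^\delta(S)$. By
\cite{CLL}, it agrees with the class of \cite{PV} for $W=x^r$, and in
cohomology with the class of \cite{FJR} for every $W$.

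\subsection{Linear models}\label{models}
To include stable maps we allow variables of weight zero, subject to an
open condition. A \emph{linear model} starts from
\begin{enumerate}
\item an irreducible smooth algebraic stack $S$ of finite type,
\item maps of vector bundles $\varphi_i:A_i\to B_i$ on $S$, for
$1\le i\le N$, together with integers $w_i\ge0$ and $d>0$, and
\item a nonempty open Deligne-Mumford substack $U$ of
$A^0=\bigoplus_{w_i=0}A_i$.
\end{enumerate}
We again write $q_i=w_i/d$, and $\varphi:A\to B$ for the direct sum.
Put $A^+=\bigoplus_{w_i>0}A_i$ and
$$V=U\times_SA^+,\qquad Z=\{a\in V:\varphi(a)=0\},\qquad
M=\{a\in U:\varphi(a)=0\}\subset Z.$$
Let $C\subset B|_Z$ be the normal cone of $Z$ in $V$. Let
$\lambda\in\Gm$ act on $A_i$ and on $B_i$ by $\lambda^{w_i}$. The last
datum of the model is a cosection $\sigma:B|_Z\to\cO_Z$ such that
\begin{enumerate}
\item[(a)] $\sigma_{\lambda\cdot a}(\lambda\cdot b)=\lambda^d\sigma_a(b)$,
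\item[(b)] $\sigma_a(b)=0$ at every point $(a,b)$ of $C$, and
\item[(c)] $\sigma_a\ne0$ at every point $a$ of $Z\smallsetminus M$.
\end{enumerate}
By (b) the class $[Z]^\loc$ is defined as above, and by (c) we may push
it forward to $A_*(M)$. Section \ref{witten} describes a linear model
with $A^0=0$ and $M=U=S$.

\section{Elementary divisors}

We fix a linear model, and denote by $m$ the generic rank of $\varphi$.

\subsection{The blow-up}\label{blowup}
Let $\rho:\tS\to S$ be a projective birational morphism, with $\tS$
smooth and irreducible, on which the ideal of $k\times k$ minors of
$\varphi$ is invertible for every $k\le m$. Such a morphism is obtained
by principalizing the product of these ideals. Principalization is
functorial for smooth morphisms \cite[Chapter 3]{Kollar}, so it applies
to stacks. The following lemma is standard; compare \cite{HL}.

\begin{lemma}\label{lm:smith}
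Locally on $\tS$ there are bases $(a_j)$ of $A$ and $(b_j)$ of $B$, and
nonzero functions $f_1\mid f_2\mid\dots\mid f_m$, such that
$$\varphi(a_j)=f_jb_j\quad(j\le m),\qquad\varphi(a_j)=0\quad(j>m).$$
Each basis vector can be chosen in one of the summands $A_i$ or $B_i$.
\end{lemma}

{\bf Proof.} Work over a local ring of a smooth chart, and suppose
$m>0$. The entries of the block diagonal matrix $\varphi$ generate an
invertible ideal, so one of them, $f_1$, generates it. Clear its row
and column by operations inside its block. This puts $\varphi$ in the
form $f_1\cdot(1\oplus\varphi')$. The ideal of $k\times k$ minors of
$\varphi$ is $f_1^k$ times the ideal of $(k-1)\times(k-1)$ minors of
$\varphi'$. Hence $\varphi'$ satisfies the same hypothesis, and we
conclude by induction. \qed

\medskip
Put $f_0=1$. Since $f_1\cdots f_k$ generates the ideal of $k\times k$
minors, the equations $f_k=0$ define effective Cartier divisors
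$$0=D_0\le D_1\le\dots\le D_m$$
on $\tS$. We set
$$E_k=D_{k+1}-D_k\quad(0\le k<m),\qquad E_m=\tS,$$
and regard these as closed substacks. For $k<m$ they may be empty or
nonreduced, and they may have components in common.

\subsection{Kernels and cokernels}\label{kernels}
On $E_k$ we define
$$K_k=\langle a_j:j>k\rangle\subset A,\qquad
I_k=\langle b_j:j\le k\rangle\subset B,\qquad Q_k=B/I_k.$$
These vector bundles do not depend on the bases. Indeed, in the
diagonal matrix $(f_1\cdots f_k)^{-1}\wedge^k\varphi$ the first entry
is $1$, and the others are divisible by $f_{k+1}/f_k$, or are zero if
$k=m$. The restriction of this matrix to $E_k$ is therefore
$$(a_1^*\wedge\dots\wedge a_k^*)\otimes(b_1\wedge\dots\wedge b_k),$$
which gives the Pl\"ucker coordinates of $K_k$ and of $I_k$.

By Lemma \ref{lm:smith} we have $K_k=\bigoplus K_{k,i}$ and
$Q_k=\bigoplus Q_{k,i}$. We write $K_k=K_k^0\oplus K_k^+$ for the parts
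of zero and of positive weight. The map $\varphi$ vanishes on $K_k$.
Thus $K_k$ is a bundle of subspaces of the kernels of $\varphi$, and
similarly $Q_k$ is a bundle of quotients of the cokernels.

Let $M_k$ be the preimage of $U$ in the total space of $K_k^0$, and let
$[M_k]$ be its fundamental cycle. It is a closed substack of
$M\times_S\tS$, so the natural morphism $\rho_k:M_k\to M$ is proper.
For spin curves $M_k$ is simply $E_k$.

\subsection{The formula}
Let $\tau$ be a variable. On $M_k$ we put
$$F_k=\frac{\prod_i e_{(q_i-1)\tau}(Q_{k,i})}
{\prod_{w_i>0}e_{q_i\tau}(K_{k,i})},\qquad
\nu_k=\begin{cases}
\dfrac{-\tau}{(\tau-D_k)(\tau-D_{k+1})}&\text{if }k<m,\\[10pt]
\dfrac{\tau}{\tau-D_m}&\text{if }k=m.
\end{cases}$$
These are Laurent polynomials in $\tau$.

\begin{theorem}\label{main}
For every linear model, the class
$$\Theta(\tau)=\sum_{k=0}^m\rho_{k*}\bigl(\nu_kF_k\cap[M_k]\bigr)
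\in A_*(M)[\tau,\tau^{-1}]$$
is a polynomial in $\tau$, and $\Theta(0)=[Z]^\loc$.
\end{theorem}

Note that $\sigma$ does not occur in the definition of $\Theta$.

\section{Proof of the formula}

\subsection{An action preserving the cosection}\label{action}
The action of Section \ref{models} preserves the equation
$\varphi(a)=0$ as a section of $B$, but it does not preserve $\sigma$.
However, $[Z]^\loc$ is defined in terms of the cone $C$, and a cone is
also preserved by scaling the fibers of $B$. So from now on we let
$T=\Gm$ act
$$\text{on $A_i$ with weight $w_i$,}\qquad
\text{on $B_i$ with weight $w_i-d$.}$$
Then $Z$ and $C$ are invariant, and by (a) the cosection is invariant
too. Let $t$ be the first Chern class of the standard representation of
$T$, and put $\tau=dt$. The equivariant weights of $A_i$ and $B_i$ are
$q_i\tau$ and $(q_i-1)\tau$. Since $T$ acts trivially on $M$, we have
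$A^T_*(M)=A_*(M)[\tau]$. Denote by $\iota:M\to Z$ the inclusion.

\begin{lemma}\label{lm:lift}
There is a class $\Theta'(\tau)\in A_*(M)[\tau]$ such that
$\Theta'(0)=[Z]^\loc$ and $\iota_*\Theta'=0^!_B[C]$ in $A^T_*(Z)$.
Moreover, $\iota_*$ is injective after inverting $\tau$.
\end{lemma}

{\bf Proof.} As $T$ is connected, each component of $C$ is invariant.
As $\sigma$ is invariant, $T$ acts on the blow-up $Z'$ of Section
\ref{witten}, and the surjection $B\to\cO_{Z'}(-F)$ is equivariant for
the natural action on the ideal of $F$. We may therefore read the
definition \eqref{eq:KL} in equivariant Chow groups, as in \cite{CKL}.
This gives a class $\Theta'$ with the first two properties.

The substack $M\subset Z$ is the zero locus of the tautological section
of $A^+$. The composite of $\iota_*$ with the refined Gysin map of this
section is multiplication by $\prod_{w_i>0}e_{q_i\tau}(A_i)$, which is
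invertible. \qed

\medskip
It remains to prove that
\begin{equation}\label{eq:goal}
0^!_B[C]=\iota_*\Theta\qquad\text{in }A^T_*(Z)[\tau^{-1}].
\end{equation}
The cosection will play no further part.

\subsection{A family of chains}\label{chains}
Let $T$ act with weight $d$ on the line $\Aff^1$ with coordinate
$\epsilon$. Let $Y$ be the blow-up of $\tS\times\Aff^1$ along the
invariant ideal
$$\prod_{j=1}^m(\epsilon,f_j)=
\bigl(\epsilon^{m-k}f_1\cdots f_k:0\le k\le m\bigr).$$
Denote by $Y_k$ the open chart on which $\epsilon^{m-k}f_1\cdots f_k$
generates this ideal. For $k<m$, its ring of functions is generated
locally over $\cO_\tS$ by $x=\epsilon/f_k$ and $y=f_{k+1}/\epsilon$.
Hence
$$Y_k=\Spec\cO_\tS[x,y]/(xy-f_{k+1}/f_k),\qquad
Y_m=\Spec\cO_\tS[\epsilon/f_m].$$

For $0\le j\le m$ we define effective Cartier divisors $G_j$ and $H_j$
on $Y$ as the zeros and the poles of $\epsilon/f_j$. On the chart $Y_k$
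they are given by
$$
\begin{array}{lll}
G_j=\{\epsilon/f_j=0\},&H_j=\varnothing&\text{if }j\le k,\\[2pt]
G_j=\varnothing,&H_j=\{f_j/\epsilon=0\}&\text{if }j>k.
\end{array}
$$
They are invariant, and $G_0$ is the fiber $\epsilon=0$. We have
$G_0\ge G_1\ge\dots\ge G_m$ and $G_j-H_j=G_0-D_j$. So in terms of
equivariant first Chern classes,
\begin{equation}\label{eq:GH}
G_j-H_j=\tau-D_j .
\end{equation}
The table also shows that $H_k$ and $G_{k+1}$ are disjoint.

For $k<m$ let $P_k=G_k\cap H_{k+1}$. This meets only the chart $Y_k$.
There $G_k$ is the locus $x=0$, which is the line over $E_k$ with
coordinate $y$, and $H_{k+1}$ is the locus $y=0$. Thus $P_k$ is an
effective Cartier divisor in $G_k$, and it maps isomorphically onto
$E_k$. Likewise $P_m=G_m$ meets only $Y_m$, and maps isomorphically
onto $E_m=\tS$.

\begin{lemma}\label{lm:graph}
The graph of $\epsilon^{-1}\varphi$ extends from $\{\epsilon\ne0\}$ to
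an invariant subbundle $\xi\subset A\oplus B$ on $Y$, and
$\xi|_{P_k}=K_k\oplus I_k$.
\end{lemma}

{\bf Proof.} An extension is unique if it exists, so the question is
local. On $Y_k$ we take the span of
$$\Bigl(\frac{\epsilon}{f_j}\,a_j,\ b_j\Bigr)\ \ (j\le k),\qquad
\Bigl(a_j,\ \frac{f_j}{\epsilon}\,b_j\Bigr)\ \ (k<j\le m),\qquad
(a_j,0)\ \ (j>m).$$
These vectors are independent at every point, and they span the graph
where $\epsilon\ne0$. The fractions of the first kind are multiples of
$\epsilon/f_k$, and those of the second kind are multiples of
$f_{k+1}/\epsilon$. So all of them vanish on $P_k$. Finally, the locus
$\varphi(a)=\epsilon b$ is invariant, because $w_i=d+(w_i-d)$. \qed

\subsection{The class of the cone}
Let $X$ be the open substack of the total space of $\xi$ where the
component in $A$ lies in $V$. It is an integral Deligne-Mumford stack,
smooth over $Y$. We denote by $G'_j$, $H'_j$ and $P'_k$ the preimages
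in $X$ of $G_j$, $H_j$ and $P_k$. The classes $D_j$ on $X$ are pulled
back from the Deligne-Mumford stack $U\times_S\tS$, on which $T$ acts
trivially. They are therefore nilpotent, and $\tau-D_j$ is invertible
once $\tau$ is.

\begin{lemma}\label{lm:telescope}
In $A^T_*(G'_0)[\tau^{-1}]$ we have
$[G'_0]=\sum_{k=0}^m\nu_k\cap[P'_k]$.
\end{lemma}

{\bf Proof.} Let $k<m$. Intersection of Cartier divisors is commutative
\cite[Theorem 2.4]{Fulton}, so
$G'_{k+1}\cdot[G'_k]=G'_k\cdot[G'_{k+1}]$ in $A^T_*(G'_0)$. We evaluate
both sides using \eqref{eq:GH}. By Section \ref{chains},
$H'_{k+1}\cdot[G'_k]=[P'_k]$ and $H'_k\cdot[G'_{k+1}]=0$. Hence
$$(\tau-D_{k+1})[G'_k]+[P'_k]=(\tau-D_k)[G'_{k+1}],$$
that is,
$$\frac{[G'_k]}{\tau-D_k}-\frac{[G'_{k+1}]}{\tau-D_{k+1}}
=-\frac{[P'_k]}{(\tau-D_k)(\tau-D_{k+1})}.$$
Sum over $k<m$ and multiply by $\tau$. Since $D_0=0$ and $G'_m=P'_m$,
the lemma follows. \qed

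\medskip
{\bf Proof of Theorem \ref{main}.} Let
$\Gamma\subset B|_V\times\Aff^1$ be the closure of the locus where
$\epsilon\ne0$ and $b=\epsilon^{-1}\varphi(a)$. This is the deformation
of $V$ to the normal cone of $Z$, and its fiber at $\epsilon=0$ is $C$
\cite[Remark 5.1.1]{Fulton}. The stack $X$ is closed in
$B|_V\times_SY$, and $Y$ is proper and birational over $S\times\Aff^1$.
So the projection $p:X\to\Gamma$ is proper, birational and equivariant.
Pushing forward the divisor of $\epsilon$, we find $p_*[G'_0]=[C]$.
Lemma \ref{lm:telescope} now gives
\begin{equation}\label{eq:cone}
[C]=\sum_{k=0}^mp_*\bigl(\nu_k\cap[P'_k]\bigr)
\qquad\text{in }A^T_*(B|_Z)[\tau^{-1}].
\end{equation}

Let $Z_k$ be the preimage of $V$ in the total space of $K_k$. It is
proper over $Z$, and it is the total space of $K_k^+$ over $M_k$. By
Lemma \ref{lm:graph}, $P'_k$ is the subbundle $I_k$ of $B|_{Z_k}$. Its
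intersection with the zero section is the equivariant Euler class of
the quotient:
$$0^!_B[P'_k]=\prod_ie_{(q_i-1)\tau}(Q_{k,i})\cap[Z_k].$$
On the other hand, the class of the zero section $M_k\subset Z_k$ is
$\prod_{w_i>0}e_{q_i\tau}(K_{k,i})\cap[Z_k]$. Thus $0^!_B[P'_k]$ is the
image of $F_k\cap[M_k]$ in $A^T_*(Z_k)[\tau^{-1}]$.

The map $0^!_B$ commutes with proper pushforward and with Chern
classes. Applying it to \eqref{eq:cone} therefore yields
\eqref{eq:goal}. By Lemma \ref{lm:lift} we conclude that
$\Theta=\Theta'$, which proves the theorem. \qed

\section{Witten's class}

\subsection{The general formula}
Let $W$ and $G$ be as in Section \ref{spin}, and let $S$ be a narrow
component of the stack of twisted $G$-spin curves, of any genus. The
ideals of minors of $\varphi$ are the Fitting ideals of
$\bigoplus R^1\pi_*\cL_i$. Theorem \ref{main} becomes:

\begin{theorem}\label{th:spin}
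Define classes $\theta_j\in A^j(S)$ by
$$\sum_{k=0}^m\rho_*\Bigl(\nu_k\prod_{i=1}^N
\frac{e_{(q_i-1)\tau}(Q_{k,i})}{e_{q_i\tau}(K_{k,i})}\cap[E_k]\Bigr)
=\sum_{j\ge0}\theta_j\,\tau^{\delta-j}.$$
Then $c_W=(-1)^\delta\theta_\delta$, and $\theta_j=0$ for all
$j>\delta$.
\end{theorem}

{\bf Proof.} Since $\rk Q_k-\rk K_k=\delta$, the left side is
homogeneous of degree $\delta$, so it has an expansion of this form.
It is the class $\Theta(\tau)$ of the linear model of Section
\ref{witten}. \qed

\medskip
Thus the $\theta_j$ behave like the Chern classes of a vector bundle of
rank $\delta$, whether or not $\bigoplus R^1\pi_*\cL_i$ is one. In the
concave case we can take $\tS=S$. Only the term $k=m$ is then present,
and $\theta_\delta$ is the top Chern class of
$\bigoplus R^1\pi_*\cL_i$.

\subsection{Codimensions zero and one}
The first two classes can be written without reference to $\tS$. Let
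$h^0_i$ and $h^1_i$ be the generic dimensions of $H^0(\cL_i)$ and
$H^1(\cL_i)$. At the generic point of a prime divisor
$\Delta\subset S$, the torsion of $R^1\pi_*\cL_i$ is, \'etale locally,
a sum of cyclic modules. Let $n_i(\Delta,l)$ be the number of these
which have length at least $l$.

\begin{corollary}
We have $\theta_0=\prod_i(q_i-1)^{h^1_i}q_i^{-h^0_i}$, and
\begin{align*}
\frac{\theta_1}{\theta_0}={}&
\sum_i\Bigl(\frac{c_1(R^1\pi_*\cL_i/\operatorname{torsion})}{q_i-1}
-\frac{c_1(\pi_*\cL_i)}{q_i}\Bigr)\\
&+\sum_\Delta\sum_{l\ge1}
\Bigl(1-\prod_i\bigl(1-q_i^{-1}\bigr)^{n_i(\Delta,l)}\Bigr)[\Delta].
\end{align*}
\end{corollary}

{\bf Proof.} Only the term $k=m$ contributes to $\theta_0$. To compute
$\theta_1$ we may discard a closed substack of $S$ of codimension two,
and so assume that $\tS=S$. Then $K_{m,i}=\pi_*\cL_i$, and $Q_{m,i}$ is
$R^1\pi_*\cL_i$ modulo torsion. The term $k=m$ contributes to
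$\theta_1/\theta_0$ the first sum, together with
$D_m=\sum_{k<m}E_k$.

Let $v_j$ be the order of $f_j$ along $\Delta$. For $k<m$, the
multiplicity of $\Delta$ in $E_k$ is the number of integers $l$ with
$v_k<l\le v_{k+1}$. For such an $l$, the ranks of $K_{k,i}$ and
$Q_{k,i}$ along $\Delta$ exceed $h^0_i$ and $h^1_i$ by
$n_i(\Delta,l)$. As $\nu_k=-\tau^{-1}+\cdots$, each such $l$
contributes $-\prod_i(1-q_i^{-1})^{n_i(\Delta,l)}[\Delta]$ through the
$k$th term. Adding these to the contribution of $D_m$ gives the second
sum. \qed

\medskip
In particular this gives every narrow four-point invariant of genus
zero, for every $W$.

As a check, take $W=x^2$, so that $\delta=0$. Then $\theta_0$ is the
parity $(-1)^{h^0}$. By Serre duality the first sum in $\theta_1$
vanishes, and the second is an effective divisor. So the relation
$\theta_1=0$ says that every $n(\Delta,l)$ is even. This is the
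familiar fact that the parity of a theta characteristic does not change
along a divisor. The relations $\theta_j=0$ for $j>\delta$ can be
viewed as its analogue for other singularities.

\subsection{Genus zero}
In genus zero the blow-up involves only the boundary.

\begin{proposition}
If $g=0$, the nonzero Fitting ideals of $\bigoplus R^1\pi_*\cL_i$ are
generated, \'etale locally, by monomials in the equations of the
boundary divisors. Hence $\rho$ can be taken to be toroidal.
\end{proposition}

{\bf Proof.} A nonzero minor of a block diagonal matrix is a product of
minors of the blocks, so it suffices to treat one line bundle $\cL$.
Fix a fiber. The direct image of $\cL$ on the coarse curve is a direct
sum of line bundles on trees of rational curves. A line bundle on such
a tree has no cohomology if it has degree $-1$ on one component and $0$
on the others. So \'etale locally on $S$ there are disjoint divisors
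$\Sigma_1$ and $\Sigma_2$, each a sum of disjoint sections avoiding the
nodes and markings, such that $\cL'=\cL(\Sigma_1-\Sigma_2)$ has no
cohomology on the fibers.

Now $R\pi_*\cL$ is represented by the matrix
$$\pi_*(\cL|_{\Sigma_2})\simeq\pi_*\cL(\Sigma_1)\longrightarrow
\pi_*(\cL(\Sigma_1)|_{\Sigma_1}).$$
The square submatrix with rows $\Sigma'_1\subset\Sigma_1$ and columns
$\Sigma'_2\subset\Sigma_2$ represents
$R\pi_*\cL'(\Sigma'_2-\Sigma'_1)$. This line bundle has Euler
characteristic zero, so it has no cohomology on any smooth fiber. Every
minor is thus invertible away from the boundary, and is therefore a
unit times a monomial. \qed

\section{Twisted stable maps to complete intersections}

\subsection{A quantum Lefschetz formula}
Let $\PP=\PP(u_0,\ldots,u_s)$ be a weighted projective stack. Let
$\mathcal X\subset\PP$ be a smooth complete intersection, with
equations $\Phi_1,\ldots,\Phi_c$ of degrees $l_1,\ldots,l_c$. The
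classical formula for the virtual class of the stack of stable maps to
$\mathcal X$ as a top Chern class fails in positive genus. For
orbifolds it can fail already in genus zero \cite{Coates}.

Fix the genus, the number of markings and the degree. A twisted stable
map to $\PP$ is a twisted curve with a line bundle $\cL$ and sections
$x_i\in H^0(\cL^{u_i})$, subject to open conditions. Balanced twisted
prestable curves with a line bundle form a smooth algebraic stack.
Choose a quasi-compact open substack which contains the image of the
stack of stable maps, and over which the coarse universal curve is
projective. Let $S$ be one of its connected components. Let $M$ and
$M_{\mathcal X}$ be the stacks of twisted stable maps to $\PP$ and to
$\mathcal X$ lying over $S$, and assume $M$ is nonempty.

On $S$ choose two-term complexes of vector bundles representing
$$R\pi_*\cL^{u_i}\ \text{ with weight }0,\qquad
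R\pi_*(\omega\otimes\cL^{-l_j})\ \text{ with weight }1,$$
and put $d=1$. The stack $M$ is open in the zero locus of $\varphi$ in
$A^0$. We choose an open Deligne-Mumford substack $U\subset A^0$ which
meets that zero locus exactly in $M$. Then $Z$ is the stack of stable
maps with fields $p_j\in H^0(\omega\otimes\cL^{-l_j})$ introduced by
Chang and Li \cite{CL}. The differential of $\sum p_j\Phi_j(x)$ is a
cosection satisfying (a), (b) and (c), which vanishes exactly on
$M_{\mathcal X}$. The comparison theorem states that
\begin{equation}\label{eq:pfields}
[Z]^\loc=(-1)^\chi\,[M_{\mathcal X}]^\vir,\qquad
\chi=\sum_j\chi(\cL^{l_j}).
\end{equation}
It is proved in \cite{CL} for the quintic, and in
\cite{CJW, Picciotto} for smooth zero loci of regular sections on
smooth projective Deligne-Mumford stacks. (The obstruction theories
relative to $S$ and relative to the stack of curves induce the same
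absolute one, since $S$ is smooth over the latter stack.)

We write $Q_k=Q_k^0\oplus Q_k^+$ for the parts of weight $0$ and $1$.
Theorem \ref{main} and \eqref{eq:pfields} give:

\begin{theorem}\label{th:lefschetz}
In every genus and degree, the Laurent polynomial
$$(-1)^\chi\sum_{k=0}^m\rho_{k*}\Bigl(\nu_k\,
\frac{e_{-\tau}(Q_k^0)\,c_{\operatorname{top}}(Q_k^+)}{e_\tau(K_k^+)}
\cap[M_k]\Bigr)$$
is a polynomial in $\tau$. Its constant term is the image of
$[M_{\mathcal X}]^\vir$ in $A_*(M)$.
\end{theorem}

Suppose the degree is large enough that all $H^1(\cL^{u_i})$ and
$H^1(\cL^{l_j})$ vanish at the generic point of $S$. Then $Q_m^0$ and
$K_m^+$ are zero. By Serre duality, $Q_m^+$ is dual to the vector
bundle $\pi_*\bigoplus\cL^{l_j}$ formed on $\tS$, which has rank
$\chi$. So the term $k=m$ contributes
$$\rho_{m*}\Bigl(c_{\operatorname{top}}
\bigl(\pi_*\textstyle\bigoplus_j\cL^{l_j}\bigr)\cap[M_m]\Bigr).$$
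For ordinary projective space this is the reduced class of
\cite{VZ, HL, CMMP}. The terms with $k<m$ lie over the locus where one
of these groups $H^1$ is nonzero, and they account for the whole
difference between the reduced class and the virtual class.

\subsection{Torus localization}
The torus $\Gm^{s+1}$ acts on $\PP$. In general it preserves neither
$\mathcal X$ nor the cosection, but it does preserve every term of
Theorem \ref{th:lefschetz}.

\begin{corollary}
Every descendant Gromov--Witten invariant of $\mathcal X$ of given
genus and given degree in $\PP$, with insertions restricted from the
orbifold cohomology of $\PP$, is a finite sum of integrals of
$\Gm^{s+1}$-equivariant classes over the fundamental classes of smooth
proper Deligne-Mumford stacks. In particular it is a sum of ordinary
Bott residues.
\end{corollary}

{\bf Proof.} Principalization provides a $\tS$ on which each
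irreducible component $\Delta$ of $D_m$, with its reduced structure, is
smooth. For $k<m$, the cycle $[M_k]$ is a linear combination of the
stacks $M_k\times_{E_k}\Delta$. Each of these is open in a vector
bundle over $\Delta$, hence smooth, and each is proper over $M$. The
same holds for $M_m$.

The torus scales the summands $\varphi_i$ of weight zero and preserves
$M$. By Section \ref{kernels} it acts on $M_k$, $K_k$ and $Q_k$ over
$\tS$. The ambient insertions and the cotangent classes lift to
equivariant classes on $M$. Now integrate them against the constant
term in Theorem \ref{th:lefschetz}. \qed

\subsection{An example}
We evaluate the formula for constant maps of genus $g\ge1$ to a
hypersurface $\mathcal X\subset\PP^s$ of degree $l$. Here
$M=\overline{\mathcal M}_{g,n}\times\PP^s$. Let $\EE$ be the Hodge
bundle and $h$ the hyperplane class.

We take for $S$ a small neighborhood of the locus where $\cL$ is
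trivial. This locus has normal bundle $\EE^\vee$. Near it, $R\pi_*\cL$
and $R\pi_*(\omega\otimes\cL^{-l})$ are locally represented by a column
and by a row, whose entries generate its ideal. So we can take for
$\tS$ its blow-up, with exceptional divisor $E$. All the nonzero $D_j$
are equal to $E$, and $M_m$ is empty. One term remains, with
$$\nu_k=\frac1{E-\tau},\quad
Q_k^0=(\EE^\vee\otimes\cO(1))^{s+1},\quad
Q_k^+=\cO(-l),\quad K_k^+=\EE\otimes\cO(-l).$$
The stack $M_k$ is the projective bundle of lines in $\EE^\vee$ over
$M$, and $\nu_k$ pushes forward to $1/e_{-\tau}(\EE^\vee)$. By the
Euler sequence,
$$\Theta(\tau)=-lh\cdot
\frac{e_{-\tau}(\EE^\vee\otimes T_{\PP^s})}{e_\tau(\EE\otimes\cO(-l))}
=(-1)^{1-g}\,e_{-\tau}(\EE^\vee\otimes T_{\mathcal X})
\cap[\overline{\mathcal M}_{g,n}\times\mathcal X].$$
This is a polynomial. Its value at $\tau=0$ is $(-1)^\chi$ times the
known virtual class of constant maps.

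\section{Some remarks on what is not proved}

The formula reduces virtual classes to classical intersection theory on
$\tS$, but it does not carry out that intersection theory. In positive
genus the centers of the blow-up include Brill--Noether loci, and we
have not reduced the resulting integrals to tautological ones. In
particular we do not decide whether the image of $c_W$ in
$\overline{\mathcal M}_{g,n}$ is tautological for every $W$ and $G$.
For an approach to the corresponding question on stable maps by
degeneration, see \cite{MR}.

We also do not treat broad markings. There the function $\sigma_a(b)$
need not vanish on the normal cone, because $W(s)$ can have residues at
the markings, so condition (b) of Section \ref{models} fails.

\end{document}
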